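\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{maintheoremalt}{Main Theorem (Alternative Form)}
\numberwithin{equation}{section}

\newcommand{\bC}{{\bf C}}
\newcommand{\bD}{{\bf D}}
\newcommand{\bT}{{\bf T}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\hG}{\widehat G}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Near-Optimal Model Reduction]
{Near-Optimal $H^\infty$ Model Reduction \\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $H^\infty$ model reduction problem asks for the stable rational
matrix function of degree at most $\kappa$ which is uniformly closest
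to a given one. It is shown that a polynomial-time construction gives
an approximant of degree at most $\kappa+m$ whose error is at most
$1+C\kappa/(m+1)$ times the optimal error for degree $\kappa$. The
constant $C$ is absolute. The exact problem for real systems is shown
to be NP-hard, even when $\kappa=1$. The first $\kappa$ poles are
located by counting negative squares, as in the theorem of Ball and
Helton. The others come from a convex program and a rounding theorem
which is independent of the size of the matrices. The method also
divides the tail sum in Glover's error bound by the number of
additional poles.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to apply the counting of negative squares
to the problem of replacing a linear system by one of lower order,
with the error measured in the $H^\infty$ norm. The problem is not
convex, and it appears in a well-known collection of unsolved problems
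of control theory \cite{AA}. We show that it is NP-hard as it stands,
and that it becomes tractable when the order is relaxed. With a fixed
percentage of extra states, however small, one can come within a
constant factor of the optimal error in polynomial time. With a
constant multiple of the states, one can come within any fixed
percentage of it.

Alpay, Constantinescu, Dijksma, and Rovnyak \cite{ACDR} derive a range
of interpolation theorems from one principle, due to Ball and Helton
\cite{BH}: when the Hermitian form of a problem has $\kappa$ negative
squares, the problem can be solved at the price of $\kappa$ poles. In
model reduction this principle solves the problem for the Hankel norm,
but leaves an error which may be large in the uniform norm. We use it
as a first step. The difference between its solution and an optimal
one has a Hankel operator of small trace norm, and that is a convex
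condition. It remains to round a solution of the convex problem to a
function of low degree. Here we use the same exchange locally. To each
dyadic arc we attach a Hermitian form, and we spend a bounded number
of poles on each of its negative squares.

The best earlier comparison with the optimal error known to us is due
to Megretski \cite{Meg}. His convex relaxation keeps the degree
$\kappa$ and loses a factor proportional to $\kappa$. The classical
bounds of Glover and Enns compare the error with the sum of the
discarded singular values, which can exceed the optimal error by a
factor as large as the number of discarded states. Some sources for
these and neighboring topics follow.
\smallskip

\noindent Hankel-norm approximation and tail-sum bounds:
\cite{AAK, BH, Enns, Glover, GCP}

\noindent Exact formulations with nonconvex constraints:
\cite{Grig, KB}

\noindent Convex relaxations: \cite{Meg, Sootla, SMD}

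\noindent The trace norm and grids of poles as substitutes for the
degree: \cite{FHB, SBTR}

\noindent Trace-class Hankel operators and rational approximation:
\cite{CR, Pek, Peller}
\smallskip

Section~\ref{S:main} states the problem and the Main Theorem.
Consequences on the disk are drawn in Section~\ref{S:disk}.
Section~\ref{S:half} passes to the half-plane, where the hardness
theorem is proved. Section~\ref{S:proof} is devoted to the proof of
the Main Theorem.

\section{Main Theorem}\label{S:main}

Let $\bD$ be the open unit disk and $\bT$ the unit circle. We write
$\|\cdot\|$ for the operator norm, $\|\cdot\|_1$ for the trace norm,
and $\|F\|_\infty$ for the supremum of $\|F(z)\|$ on $\bT$. Functions
take values in the $d\times d$ matrices; rectangular matrices are
included by padding with zeros.

The {\bf degree} of a rational matrix function is its McMillan degree,
the sum of the local degrees of its poles in the extended plane. Local
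degrees, and hence degrees, are subadditive under both sums and
products. A {\bf stable function} is a rational matrix function with
no poles in the closed disk. If it has degree $n$, it has a minimal
{\bf realization}
\[
 G(z)=\sum_{j=0}^\infty G_jz^j=G_0+zc(1-zA)^{-1}b,
\]
where $A$ is an $n\times n$ matrix with spectral radius $\rho<1$. Its
{\bf Hankel operator} $H_G=[G_{i+j+1}]_{i,j\ge0}$ on $\ell^2(\bC^d)$
has rank $n$ and singular values
$\sigma_1(G)\ge\sigma_2(G)\ge\cdots$. The Hankel operator of any
bounded function on $\bT$ is formed in the same way from its Fourier
coefficients of positive index, and its norm is at most the uniform
norm of the function.

\medskip\noindent{\bf The $H^\infty$ Model Reduction Problem.}
{\it Given a stable function $G$ and an integer $\kappa\ge0$, find a
stable function $R$ of degree at most $\kappa$ whose error attains, or
comes close to,
\[
 E_\kappa(G)=\inf\{\|G-R\|_\infty : R \text{ stable},\ \deg R\le\kappa\}.
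\]}

When $\kappa<n$, put
\[
 L=\log\frac{2\sigma_1(G)}{\sigma_{\kappa+1}(G)}+\log\frac1{1-\rho}.
\]
A construction runs in {\bf polynomial time} if, starting from a
realization, it uses a number of steps polynomial in $n$, $d$, and
$L$. A step is an arithmetic operation, a standard matrix
decomposition of polynomial size, or the solution of a semidefinite
program of polynomial size. Only one such program will be needed. This
is a real-number model, and rounding errors are not analyzed. For a
realization with rational entries, $L$ is at most polynomial in the
bit length. Indeed, the numbers $\sigma_j(G)^2$, $j\le n$, and
$1-\rho^2$ are nonzero eigenvalues of rational matrices of polynomial
bit length, namely the product of the Gramians and $1-A\otimes\bar A$.

\begin{maintheorem}
There is an absolute constant $C$ such that the following hold for
every stable function $G$, of any size, and every integer $m\ge0$.
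\begin{enumerate}
\item[(1)] For every $\kappa\ge1$, one can construct in polynomial
time a stable function $R$ such that
\[
 \deg R\le\kappa+m,\qquad
 \|G-R\|_\infty\le\Big(1+\frac{C\kappa}{m+1}\Big)E_\kappa(G).
\]
If $G$ has real coefficients, so does $R$.
\item[(2)] $E_m(G)\le C\,\|H_G\|_1/(m+1)$.
\end{enumerate}
\end{maintheorem}

For scalar functions, part (2) follows from a theorem of
Pekarski\u\i\ \cite{Pek} together with Peller's description of
trace-class Hankel operators \cite{Peller}. Applying that result entry
by entry gives a constant which grows with $d$. What is new in (2) is
the independence of $d$. Part (1) appears to be new even for $d=1$.
For $m=0$ it gives a factor of order $\kappa$, as in \cite{Meg}. We do
not decide whether a constant factor is possible with $m=0$.

The form $\gamma^2-H_G^*H_G$ has at most $\kappa$ negative squares
exactly when $\gamma\ge\sigma_{\kappa+1}(G)$. The exchange of these
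squares for poles is due to Adamjan, Arov, and Kre\u\i n \cite{AAK} in
the scalar case and to Ball and Helton \cite{BH} for matrices. We need
the constructive version of Glover \cite[\S\S6, 7, 9]{Glover},
transferred to the disk.

\begin{theorem}\label{th:AAK}
For every stable $G$ and $\kappa\ge0$ there are stable functions $\hG$
and $Y$ such that $\deg\hG\le\kappa$,
\[
 \|G(z)-\hG(z)-Y(1/z)\|_\infty\le\sigma_{\kappa+1}(G),
\]
and $\sigma_j(Y)\le\sigma_{j+\kappa+1}(G)$ for all $j\ge1$. They are
obtained from a realization of $G$ by solving linear matrix equations
and computing matrix decompositions, and they can be taken real when
$G$ is real.
\end{theorem}

Since $H_R$ has rank at most $\kappa$ for every competitor $R$,
\begin{equation}\label{eq:lower}
 \sigma_1(G-\hG)\le\sigma_{\kappa+1}(G)\le E_\kappa(G).
\end{equation}
A standard consequence of the case $\kappa=0$ is that poles in the
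disk can be removed from an approximant.

\begin{lemma}\label{lem:stabilize}
Let $F$ be stable, and let $R$ be rational with no poles on $\bT$.
Then one can construct a stable $R'$ with $\deg R'\le\deg R$ and
$\|F-R'\|_\infty\le2\|F-R\|_\infty$.
\end{lemma}

\begin{proof}
Write $R(z)=R_+(z)+R_-(1/z)$ with $R_\pm$ stable, so that
$\deg R=\deg R_++\deg R_-$. The functions $R_-(z)$ and $(R-F)(1/z)$
have the same Hankel operator, whence
$\sigma_1(R_-)\le\|F-R\|_\infty$. Apply Theorem~\ref{th:AAK} to $R_-$
with $\kappa=0$, and absorb the constant $\widehat R_-$ into $Y$. Then
$\deg Y\le\deg R_-$ and $\|R_-(1/z)-Y(z)\|_\infty\le\sigma_1(R_-)$.
Take $R'=R_++Y$.
\end{proof}

\section{Model reduction on the unit disk}\label{S:disk}

Two choices of $m$ give the statements made in the Introduction.

\begin{corollary}
Let $G$ be stable, $\kappa\ge1$, and $\varepsilon>0$. In polynomial
time one can construct
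\begin{enumerate}
\item[(1)] a stable function of degree at most $(1+\varepsilon)\kappa$
with error at most $(1+C/\varepsilon)E_\kappa(G)$;
\item[(2)] a stable function of degree at most
$(1+C/\varepsilon)\kappa$ with error at most
$(1+\varepsilon)E_\kappa(G)$.
\end{enumerate}
\end{corollary}

\begin{proof}
In part (1) of the Main Theorem take
$m=\lfloor\varepsilon\kappa\rfloor$ and
$m=\lfloor C\kappa/\varepsilon\rfloor$.
\end{proof}

Glover's bound \cite{Glover} is
$E_\kappa(G)\le\sum_{j>\kappa}\sigma_j(G)$. Additional poles allow the
sum to be divided by their number.

\begin{theorem}\label{th:tail}
For every stable $G$, of any size, and all $\kappa,m\ge0$,
\begin{equation}\label{eq:tail}
 E_{\kappa+m}(G)\le2\sigma_{\kappa+1}(G)
   +\frac{2C}{m+1}\sum_{j\ge\kappa+2}\sigma_j(G).
\end{equation}
\end{theorem}

\begin{proof}
Take $\hG$ and $Y$ from Theorem~\ref{th:AAK}. If $Y'$ is stable of
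degree at most $m$, then $\hG(z)+Y'(1/z)$ has degree at most
$\kappa+m$ and is within $\sigma_{\kappa+1}(G)+\|Y-Y'\|_\infty$ of $G$
on $\bT$. By Lemma~\ref{lem:stabilize},
$E_{\kappa+m}(G)\le2\sigma_{\kappa+1}(G)+2E_m(Y)$. Now apply part (2)
of the Main Theorem to $Y$.
\end{proof}

\begin{corollary}
Inequality \eqref{eq:tail} holds for every bounded holomorphic matrix
function $G$ on $\bD$ whose Hankel operator is of trace class. In
particular, if $\sigma_j(G)\le j^{-\alpha}$ for all $j$, where
$\alpha>1$, then $E_m(G)\le C_\alpha m^{-\alpha}$ for $m\ge1$, with
$C_\alpha$ depending only on $\alpha$.
\end{corollary}

The tail-sum bound for such functions \cite{GCP} gives
$m^{1-\alpha}$. The exponent $-\alpha$ is best possible because
$E_m(G)\ge\sigma_{m+1}(G)$.

\begin{proof}
The Hankel operator of $G(e^{i\theta}z)$ depends continuously on
$\theta$ in the trace norm. Hence the Hankel operators of the Fej\'er
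means of $G$ converge to $H_G$ in that norm. By
Lemma~\ref{lem:atoms} below, applied to their differences, the means
also converge uniformly. Thus \eqref{eq:tail} passes to the limit. For
the last assertion, take both indices in \eqref{eq:tail} equal to
$\lfloor m/2\rfloor$.
\end{proof}

\section{Model reduction on a half-plane}\label{S:half}

The substitution $z=(1-s)/(1+s)$ preserves degrees and uniform norms,
as well as real and rational coefficients. All of the preceding
results therefore hold for continuous-time systems. In this section
{\bf stable} means rational and bounded on the right half-plane. In
this setting it is convenient to show that some relaxation of the
problem is unavoidable.

\begin{theorem}\label{th:hard}
Let a real stable $d\times d$ function $G$ be given by a realization
with rational entries, and put $\eta=1/(1000d^2)$. It is NP-hard to
distinguish between the following cases.
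\begin{enumerate}
\item[(1)] Some real stable $R$ of degree at most one has
$\|G-R\|_\infty\le1+\eta/1000$.
\item[(2)] Every such $R$ has $\|G-R\|_\infty>1+\eta/500$.
\end{enumerate}
\end{theorem}

The size $d$ is part of the input. We make no hardness claim for
scalar functions.

\begin{proof}
We reduce from one-in-three satisfiability without negations
\cite{Schaefer}. Given triples $\{i,j,k\}$ in $\{1,\dots,d-1\}$, the
question is whether there are signs $x_0=1$, $x_i=\pm1$ with
$x_0+x_i+x_j+x_k=0$ for every triple.

A {\bf test} is a pair $(U,t)$, where $U$ is a real matrix of rank one
and norm one and $t\in\{0,1\}$. Its two {\bf targets} are
$(\eta t\pm1)U$. Let $e_0,\dots,e_{d-1}$ be the standard basis. The
list $\calA$ consists of all tests $(e_ie_j^T,0)$. The list $\calB$
consists of the tests
\[
 (e_ie_i^T,1),\qquad
 \big(\tfrac12(e_0+e_i)(e_0-e_i)^T,0\big),\qquad
 \big(\tfrac12e_0(e_0+e_i+e_j+e_k)^T,0\big),
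\]
taken for $i\ge0$, for $i\ge1$, and for the given triples,
respectively. Write $\ip UX=\tr U^TX$. A solution $x$ satisfies
$\ip U{xx^T}=t$ for all tests in $\calB$.

Write down the targets of $\calA,\calA,\calB,\calB$ in this order,
with a zero matrix between consecutive targets. Between the second
$\calA$ and the first $\calB$ use two zeros. Call the sequence
$S_0,\dots,S_n$, the two zeros being $S_{l-1}$ and $S_l$. With
$M=10^5n/\eta$, set
\[
 G(s)=S_0+\sum_{j=1}^n(S_j-S_{j-1})\varphi_j(s),\qquad
 \varphi_j(s)=\frac{s}{s+M^{2j}}.
\]
This function has a rational realization of polynomial bit length.
Divide the imaginary axis into the bands
$M^{2j-1}\le|s|\le M^{2j+1}$, $1\le j\le n$, extending the first to
$0$ and the last to $\infty$. On the $j$-th band, $\varphi_i$ is
within $1/M$ of $1$ for $i<j$ and of $0$ for $i>j$. Thus $G$ is within
$2n/M$ of $(1-\varphi_j)S_{j-1}+\varphi_jS_j$ there. This matrix is
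zero or a target multiplied by a number $\varphi$ with
$|\varphi-\frac12|=\frac12$. In particular $\|G\|_\infty\le3$.
Similarly, at $s_j=iM^{2j+1}$ we have $\|G(s_j)-S_j\|\le2n/M$ for
$0\le j\le n$.

Suppose that $x$ is a solution. Put $X=\eta xx^T$ and $R=X\varphi_l$.
On the first $l$ bands the error is at most $1+(2n+1)/M$. On a later
band, $G-R$ is within $(2n+1)/M$ of
\[
 \varphi(\eta t\pm1)U-X=\lambda U-(X-\eta tU),\qquad
 \lambda=\varphi(\eta t\pm1)-\eta t,
\]
for a test in $\calB$. Here $|\lambda|\le1$, and $X-\eta tU$ is the
component of $X$ orthogonal to $U$. The Hilbert--Schmidt norm of the
displayed matrix is therefore at most
$(1+\eta^2d^2)^{1/2}\le1+\eta/2000$. So case (1) holds.

Conversely, suppose that $R(s)=D+Xs/(s+a)$ has error at most
$1+\eta/500$, where $a>0$, $D$ and $X$ are real, and $\rank X\le1$.
Then $\|R\|_\infty\le5$ and $\|X\|\le10$. The value $R(s_j)$ is within
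$10/M$ of $D$ for an initial segment of indices and within $10/M$ of
$D+X$ for a final segment, and these segments omit at most one index.
One copy of $\calA$ lies entirely in one segment, and so does one copy
of $\calB$. Hence there are $R_1,R_2\in\{D,D+X\}$ which are within
$1+\eta/300$ of all targets of $\calA$ and of $\calB$, respectively.

Using both targets of each test, we see that the entries of $R_1$ have
modulus at most $\eta/300$, and that $|\ip U{R_2}-\eta t|\le\eta/300$
on $\calB$. The moduli of the entries of each $U$ have sum at most
$2$. Thus $Y=(R_2-R_1)/\eta$ has rank at most one and
$|\ip UY-t|\le0.01$ on $\calB$. It follows that $|Y_{ii}-1|\le0.01$
and $|Y_{0i}-Y_{i0}|\le0.04$. Since $Y_{0i}Y_{i0}=Y_{00}Y_{ii}$, each
$Y_{0i}$ is within $0.05$ of a sign $x_i$, with $x_0=1$. For each
triple the integer $x_0+x_i+x_j+x_k$ has modulus less than one, so $x$
is a solution.
\end{proof}

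\section{Proof of the main result}\label{S:proof}

We return to the disk. The notation $a\lesssim b$ means that $a$ is at
most an absolute constant times $b$, and $O(\cdot)$ is used in the
same sense. For $w\in\bD$ put
\[
 \beta_w(z)=\frac{(1-|w|)z}{1-\bar wz},
\]
so that $|\beta_w|\le1$ on the closed disk. An {\bf atom} is a
function $\beta_wX$, where $X$ is a matrix. Its {\bf depth} is $1-|w|$
and its {\bf mass} is $\|X\|_1$. The first lemma is a form of the
decomposition of Coifman and Rochberg \cite{CR} and Peller
\cite{Peller}. A proof is included to show that the constant does not
depend on $d$.

\begin{lemma}\label{lem:atoms}
If $F$ is stable, then $F-F(0)$ is a uniform limit of finite sums of
atoms of total mass at most $6\|H_F\|_1$. In particular,
$\|F-F(0)\|_\infty\le6\|H_F\|_1$.
\end{lemma}

\begin{proof}
Let $da$ be normalized area measure on $\bD$, and set
\[
 \Phi(w)=\sum_{i,j\ge0}(i+1)(j+1)F_{i+j+1}w^{i+j}
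        =\sum_{k\ge0}\binom{k+3}{3}F_{k+1}w^k.
\]
For $x\in\ell^2(\bC^d)$, the function $\tilde x(w)=\sum(i+1)x_iw^i$
satisfies $\int\|\tilde x\|^2(1-|w|^2)\,da\le\|x\|^2$. A singular
value decomposition $H_F=\sum\sigma_lx_ly_l^T$ gives
$\Phi=\sum\sigma_l\tilde x_l\tilde y_l^{\,T}$, and so
$\int\|\Phi\|_1(1-|w|^2)\,da\le\|H_F\|_1$. Since
$\int|w|^{2k}(1-|w|^2)^2\,da=\frac13\binom{k+3}3^{-1}$,
\[
 F(z)-F(0)=3\int\beta_w(z)\,(1+|w|)(1-|w|^2)\Phi(w)\,da(w).
\]
The map $w\mapsto\beta_w$ is bounded and continuous in the uniform
norm, and we approximate it by simple functions.
\end{proof}

The next theorem is the heart of the matter. Stopping on dyadic arcs
when enough mass has accumulated is a classical device for scalar
functions \cite{BS}. For matrices we must stop only in certain
directions. This is done by multiplying by rational contractions which
differ from the identity in those directions.

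\begin{theorem}\label{th:round}
Let $F$ be a sum of $\nu$ atoms of total mass $\mu$, all of depth at
least $2^{-N}$, where $N\ge2$. For every $m\ge0$ there is a stable $R$
with
\[
 \deg R\le m,\qquad \|F-R\|_\infty\lesssim\mu/(m+1).
\]
It can be constructed in a number of steps polynomial in $\nu,N,d,m$.
\end{theorem}

\begin{proof}
It is enough to construct, for any such $F$, a rational $R$ with no
poles on $\bT$ and
\begin{equation}\label{eq:goal}
 \deg R\lesssim\mu,\qquad \|F-R\|_\infty\lesssim1.
\end{equation}
For then we may scale $F$ so that its mass is a small absolute
multiple of $m+1$, and apply Lemma~\ref{lem:stabilize}.

For $2\le n\le N$ let $h=2^{-n}$, and divide $\bT$ into $2^n$ dyadic
arcs $I$, said to have level $n$, with midpoints $\zeta_I$. Put
$w_I=(1-h)\zeta_I$ and
\[
 \psi_I(z)=\frac{h^2z}{(1-\bar w_Iz)(z-w_I)}.
\]
On $\bT$ we have $\psi_I=|\beta_{w_I}|^2$, and $\psi_I\ge1/18$ on $I$.
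Sums over $I$ or $J$ will run over the arcs of one level. If
$|w|\le1-h$, the mean of the Poisson kernel of $w$ over the points
$\zeta_I$ is at most $(1+|w|^{1/h})/(1-|w|^{1/h})<3$. Hence
\begin{equation}\label{eq:poisson}
 \sum_I\frac{h^2}{|\zeta_I-w|^2}\le\frac{3h}{1-|w|}.
\end{equation}
Taking $w=(1-h)z$ gives $\sum_J\psi_J\le3$ on $\bT$. On any arc of its
level, $\psi_J$ varies by a factor of at most $(1+2\pi)^2<54$. So the
circulant matrix $c_{IJ}=\sup_I\psi_J$ has row and column sums at most
$K=162$. If $|w|\le1-2h$, both $|w-w_I|$ and $|1-\bar w_Iw|$ are at
least $|w-\zeta_I|/2$, and \eqref{eq:poisson} gives
\begin{equation}\label{eq:outside}
 \sum_I|\psi_I(1/\bar w)|\le\frac{12h}{1-|w|}.
\end{equation}

We start from $F_N=F$. For $n=N,\dots,2$, Steps 1--3 turn a sum $F_n$
of atoms of depth at least $h$ into a sum $F_{n-1}$ of atoms of depth
at least $2h$.

\smallskip\noindent{\it Step 1: moving the shallow atoms.}
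Let $\beta_wX$ be an atom of $F_n$ of depth $t<2h$. Assign it to the
arc $I$ containing $w/|w|$, and let $w'$ be the point of depth $2t$ on
the same radius. With $u_I(z)=(z-w_I)/(1-\bar w_Iz)$, we have
\[
 \frac{1-\bar w_Iz}{1-\bar wz}
 =\frac{1-|w_I|^2}{1-w_I\bar w}\cdot
  \frac1{1-\overline{u_I(w)}\,u_I(z)},
\]
and the first factor on the right has modulus at most $2$. Therefore
\[
 \beta_w-\tfrac12\beta_{w'}
 =\frac{t(\bar w-\bar w')z^2}{(1-\bar wz)(1-\bar w'z)}
 =\frac{\lambda\,\beta_{w_I}^2}
  {\big(1-\overline{u_I(w)}u_I\big)\big(1-\overline{u_I(w')}u_I\big)},
 \qquad|\lambda|\le16.
\]
Since $|1-\bar w_Iw|$ and $|1-\bar w_Iw'|$ are less than $9h$, both
$|u_I(w)|$ and $|u_I(w')|$ are at most $q=(80/81)^{1/2}$.

Replace each such atom by $\frac12\beta_{w'}X$, and call the resulting
sum $F_n'$. If $\mu_I$ is the total mass assigned to $I$, then
\[
 F_n-F_n'=\sum_I\beta_{w_I}^2\sum_{j\ge0}u_I^jB_{Ij},\qquad
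 \|B_{Ij}\|_1\le16(j+1)q^j\mu_I.
\]
Split $B_{Ij}=B_{Ij}'+B_{Ij}''$, where $B_{Ij}'$ is the part of the
singular value decomposition with singular values greater than
$(j+1)^{-2}$. Correspondingly write $F_n-F_n'=Q_n+\Delta_n$. Since
$\rank B_{Ij}'\le(j+1)^2\|B_{Ij}\|_1$, the sum defining $Q_n$ is
finite and
\begin{equation}\label{eq:Q}
 \deg Q_n\le\sum_{I,j}(j+2)\rank B_{Ij}'\lesssim\sum_I\mu_I.
\end{equation}
With $|B|=(B^*B)^{1/2}$, put
\[
 S_I=\sum_j\big(|B_{Ij}''|+|B_{Ij}''^{\,*}|\big),\qquad
 D_I=\sum_Jc_{IJ}S_J.
\]
Then $0\le S_I\le4$, $0\le D_I\le4K$, and
$\sum_I\tr D_I\lesssim\sum_I\mu_I$. The inequality
$2|\ip{Bx}y|\le\ip{|B|x}x+\ip{|B^*|y}y$ gives
\begin{equation}\label{eq:Delta}
 2|\ip{\Delta_n(z)x}y|\le\ip{D_Ix}x+\ip{D_Iy}y,\qquad z\in I.
\end{equation}

\smallskip\noindent{\it Step 2: counting negative squares.}
We attach a matrix $W_I$ with $0\le W_I\le2$ to each arc. Let $I'$ and
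$I''$ be the halves of $I$, with $W_{I'}=W_{I''}=0$ when $n=N$, and
put
\[
 V_I=D_I+W_{I'}+W_{I''},\qquad\text{so that}\quad 0\le V_I\le4K+4.
\]
Let $P_I$ be the projection onto the negative spectral subspace of
$1-V_I$, and let $U_I=V_I(1-P_I)$. Thus $0\le U_I\le1$. Define
\[
 Z_n(z)=\frac1{2K}\sum_J\psi_J(z)P_J,\qquad
 Y_I=\frac1{2K}\sum_Jc_{IJ}P_J,\qquad
 W_I=U_I+U_IY_IU_I.
\]
Then
\begin{equation}\label{eq:Z}
 \frac{P_I}{36K}\le Z_n(z)\le Y_I\le\frac12,\qquad z\in I,
\end{equation}
and in particular $0\le W_I\le2$. Let $r_n=\sum_I\rank P_I$. We have
$\tr W_I\le\tr V_I-\rank P_I+\tr Y_I$ and $\sum_I\tr Y_I\le r_n/2$.
Hence
\begin{equation}\label{eq:trace}
 \frac{r_n}2+\sum_I\tr W_I\le\sum_I\tr D_I+\sum_I\tr(W_{I'}+W_{I''}).
\end{equation}

\smallskip\noindent{\it Step 3: exchanging them for poles.}
Put $\pi_n=1-Z_n$, so that $\deg\pi_n\le2r_n$. Let $\beta_wX$ be an
atom of $F_n'$. It has depth $t\ge2h$ and a simple pole at
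$p=1/\bar w$, possibly infinite. By \eqref{eq:outside},
\begin{equation}\label{eq:small}
 \|Z_n(p)\|\le h/(27t).
\end{equation}
Form $F_{n-1}$ by replacing each $X$ with
$\pi_n(p)^{-1}X\pi_n(p)^{-1}$. The poles of the atoms then cancel in
$T_n=F_n'-\pi_nF_{n-1}\pi_n$. The only remaining poles are those of
$\pi_n$, at which $F_n'$ and $F_{n-1}$ are holomorphic. Thus
\begin{equation}\label{eq:recursion}
 F_n=Q_n+T_n+\Delta_n+\pi_nF_{n-1}\pi_n,\qquad \deg T_n\le4r_n.
\end{equation}

\smallskip\noindent{\it Step 4: the approximant and its degree.}
Follow one atom through the construction. While it rests at depth $t$,
it undergoes Step~3 for distinct dyadic values $h\le t/2$, whose sum
is at most $t$. By \eqref{eq:small}, its mass grows during this time
by a factor of at most $(26/27)^{-2}<3/2$. Each move halves the mass.
Therefore the sum of $\mu_I$ over all levels, together with the mass
of $F_1$, is at most $\frac32\mu\sum_{i\ge0}(3/4)^i=6\mu$. Summing
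\eqref{eq:Q} and \eqref{eq:trace} over $n$, and noting that the traces
of the $W_I$ telescope, we obtain
\[
 \sum_n\deg Q_n+\sum_nr_n\lesssim\mu.
\]

The atoms of $F_1$ have depth at least $1/2$, so
$F_1=\sum_{j\ge0}z^{j+1}B_j$ with $\|B_j\|_1\le6\mu2^{-j}$. Split
$B_j$ as in Step~1 and put $R_1=\sum z^{j+1}B_j'$. Then
$\deg R_1\lesssim\mu$ and $\|F_1-R_1\|_\infty\le2$. Define
\[
 R_n=Q_n+T_n+\pi_nR_{n-1}\pi_n,\qquad R=R_N.
\]
Since $\deg R_n\le\deg R_{n-1}+\deg Q_n+8r_n$, the first half of
\eqref{eq:goal} holds.

\smallskip\noindent{\it Step 5: the error.}
Fix $z\in\bT$ and unit vectors $x_N,y_N$, and evaluate all functions
at $z$. The matrices $\pi_n$ are Hermitian contractions. Put
$x_{n-1}=\pi_nx_n$ and $y_{n-1}=\pi_ny_n$. By \eqref{eq:recursion},
\begin{equation}\label{eq:error}
 \ip{(F-R)x_N}{y_N}
 =\ip{(F_1-R_1)x_1}{y_1}+\sum_{n=2}^N\ip{\Delta_nx_n}{y_n}.
\end{equation}
Let $\epsilon_n=\ip{Z_nx_n}{x_n}$. As $0\le Z_n\le1$, we have
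$\epsilon_n\le\|x_n\|^2-\|x_{n-1}\|^2$, so $\sum\epsilon_n\le1$.

Let $I$ be the arc of level $n$ containing $z$, and $I'$ the half of
$I$ containing $z$. Expand using $x_n=x_{n-1}+Z_nx_n$, and apply the
Schwarz inequality for the form $Z_n$ to the cross term. This gives
\begin{align*}
 \ip{U_Ix_n}{x_n}
 &\le\ip{U_Ix_{n-1}}{x_{n-1}}
     +\ip{Z_nU_Ix_{n-1}}{U_Ix_{n-1}}+2\epsilon_n\\
 &\le\ip{W_Ix_{n-1}}{x_{n-1}}+2\epsilon_n.
\end{align*}
Also $D_I+W_{I'}\le V_I\le U_I+(4K+4)P_I$, and
$\ip{P_Ix_n}{x_n}\le36K\epsilon_n$ by \eqref{eq:Z}. Hence
\begin{equation}\label{eq:telescope}
 \ip{D_Ix_n}{x_n}\le\ip{W_Ix_{n-1}}{x_{n-1}}-\ip{W_{I'}x_n}{x_n}
   +O(\epsilon_n).
\end{equation}
On summing over $n$, the terms involving $W$ telescope, and the total
is $O(1)$. The same holds for the vectors $y_n$. Now
\eqref{eq:Delta} and \eqref{eq:error} give the second half of
\eqref{eq:goal}.

\smallskip\noindent{\it Step 6: the number of operations.}
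After scaling, $\mu\lesssim m+1$. Two truncations make the
construction efficient. First, cut off the series in $j$ after
$O(\log(N(2+\mu)))$ terms, so that the omitted part has norm at most
$1/N$ at each level. This adds at most $1$ to \eqref{eq:error}.

Second, replace $c_{IJ}$ by zero when $I$ and $J$ are more than $N$
arcs apart. For arcs which are $i$ apart, $c_{IJ}\lesssim(1+i)^{-2}$,
so the omitted entries of a row have sum $O(1/N)$. Then
\eqref{eq:Delta}, for vectors of norm at most one, and the inequality
$Z_n\le Y_I$ hold up to an additive $O(1/N)$. So does
\eqref{eq:telescope}, and the other estimates are unaffected. The
total error is still $O(1)$.

An arc now carries nonzero data only if one of its halves does, or if
it is within $N$ arcs of an arc $J$ with $\mu_J\ne0$ or $P_J\ne0$.
Over all levels there are $O(N\nu+\mu)$ such arcs $J$. So only
polynomially many arcs need to be visited. All of the rational
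functions involved have polynomially bounded degree. Their sums,
products, and minimal realizations are computed by linear algebra, as
is the function in Lemma~\ref{lem:stabilize}.
\end{proof}

We also need an estimate of Bernstein type. Let $F$ be stable of
degree at most $\nu$, where $\nu\ge1$, with poles $1/\bar w_j$ listed
according to their local degrees. Put $w_0=0$ and
$\ell_F(z)=\min_{j\ge0}|z-w_j|$.

\begin{lemma}\label{lem:bernstein}
If $\zeta\in\bT$ and $|z-\zeta|\le\ell_F(\zeta)/(4\nu)$, then
\[
 \|F(z)-F(\zeta)\|\lesssim\nu^2\sigma_1(F)\,|z-\zeta|/\ell_F(\zeta).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:atoms}, $\|F-F(0)\|\le M=6\nu\sigma_1(F)$ on the
closed disk. Let $B$ be the Blaschke product with zeros $w_j$,
$j\ge1$. The maximum principle gives $\|F-F(0)\|\le M|B|$ outside the
disk. For $|z-\zeta|\le\ell_F(\zeta)/(4\nu)$ we have
$|B(z)|\le((4\nu+1)/(4\nu-1))^\nu\le2$, and hence
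$\|F(z)-F(\zeta)\|\le3M$. Apply the Schwarz lemma.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Part (2) follows from Lemma~\ref{lem:atoms} and
Theorem~\ref{th:round}.

For part (1), let $n=\deg G$. If $\kappa+m\ge n$, take $R=G$.
Otherwise put
\[
 \sigma=\sigma_{\kappa+1}(G),\qquad E=E_\kappa(G),\qquad
 \delta=\frac1{8n^3},\qquad
 r=1-\frac{(1-\rho)\delta\sigma}{\sigma_1(G)}.
\]
By Lemma~\ref{lem:bernstein}, $\|G(z)-G(rz)\|_\infty\lesssim\sigma/n$.
Take $\hG$ from Theorem~\ref{th:AAK}, and set
$\Gamma(z)=G(z)-\hG(rz)$. Replacing $z$ by $rz$ does not increase the
norm of a Hankel operator, so $\sigma_1(\Gamma)\lesssim\sigma$ by
\eqref{eq:lower}. Moreover $\deg\Gamma\le2n$, and the points $w_j$
defining $\ell=\ell_\Gamma$ satisfy $|w_j|\le r$.

We next choose a finite set of candidate poles. Let
\[
 \Omega=\{w\in\bD:1-|w|\ge\delta\,\ell(w)/2\}.
\]
A point of $\Omega$ of depth $t$ lies within $2t/\delta$ of some
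$w_j$, and consequently $t\ge\delta(1-r)/3$. For each $j$ and each
dyadic $h\in[\delta(1-r)/6,1]$, take those points of a square grid of
mesh $\delta h/2$ which have depth at least $h/2$ and lie within
$5h/\delta$ of $w_j$. Let $\calW$ be the set of all these points.
Every $w\in\Omega$ is within $\delta(1-|w|)$ of some $v\in\calW$, and
then
\begin{equation}\label{eq:net}
 \|\beta_w-\beta_v\|_\infty\le2\delta.
\end{equation}
The size of $\calW$, and the logarithm of the reciprocal of its least
depth, are bounded by polynomials in $n$ and $L$.

Consider the problem of minimizing $\gamma$, over matrices $D$ and
$X_v$, subject to
\begin{equation}\label{eq:sdp}
 \Big\|\Gamma-D-\sum_{v\in\calW}\beta_vX_v\Big\|_\infty\le\gamma,
 \qquad\sum_{v\in\calW}\|X_v\|_1\le36\kappa\gamma.
\end{equation}
The function in the first constraint has a realization in which the
unknowns enter only the output and feedthrough matrices, and do so
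affinely. By the bounded real lemma \cite{BEFB} and the semidefinite
description of the trace norm \cite{FHB}, this is a semidefinite
program of polynomial size. We claim that its value is at most
$(1+O(1/n))E$.

Choose a stable $R_0$ of degree at most $\kappa$ with error at most
$(1+1/n)E$. By \eqref{eq:lower}, the Hankel operator of
$R_0(rz)-\hG(rz)$ has norm at most $3E$. Its rank is at most
$2\kappa$. Lemma~\ref{lem:atoms} therefore gives a finite sum
$F=D+\sum\beta_wX_w$ with $\sum\|X_w\|_1\le36\kappa E$ and
\begin{equation}\label{eq:feasible}
 \|\Gamma(z)-F(z)\|\le(1+O(1/n))E,\qquad|z|\le1.
\end{equation}

Put $s(z)=1-\delta\ell(z)$, and evaluate \eqref{eq:feasible} at
$z=s(\zeta)\zeta$, where $\zeta\in\bT$. By Lemma~\ref{lem:bernstein},
$\Gamma(z)$ differs from $\Gamma(\zeta)$ by $O(\sigma/n)$. On the
radius ending at $\zeta$, the quantity $|1-\bar wz|$ is at least
$1-|w|$ and at least $|\zeta-w|/2$, so $|\beta_w'|\le2/|\zeta-w|$
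there. Since $|s(\zeta)-s(w)|\le\delta|\zeta-w|$,
\[
 |\beta_w(s(\zeta)\zeta)-\beta_w(s(w)\zeta)|\le2\delta.
\]
Now $\beta_w(s(w)\zeta)=\lambda_w\beta_{\tilde w}(\zeta)$, where
$\tilde w=s(w)w$ and $0\le\lambda_w\le1$. The point $\tilde w$ belongs
to $\Omega$, because $1-|\tilde w|\ge\delta\ell(w)$ and
$\ell(\tilde w)\le2\ell(w)$. By \eqref{eq:net}, we may thus replace
each $\beta_w(s(\zeta)\zeta)X_w$ by $\lambda_w\beta_v(\zeta)X_w$, with
$v\in\calW$ independent of $\zeta$. This does not increase the mass,
and it changes the sum by at most $4\delta\cdot36\kappa E=O(E/n)$. The
claim is proved.

Solve \eqref{eq:sdp}; relative accuracy $1/n$ is sufficient. Apply
Theorem~\ref{th:round} to $\sum\beta_vX_v$ to obtain a stable $Q$ of
degree at most $m$, and put $R(z)=\hG(rz)+D+Q(z)$. Then
$\deg R\le\kappa+m$ and
\[
 \|G-R\|_\infty\le\Big(1+\frac{O(\kappa)}{m+1}\Big)\gamma
 \le\Big(1+\frac{O(\kappa)}{m+1}\Big)E,
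\]
since $m+1\le n$ and $\kappa\ge1$.

If $G$ is real, take $\hG$ real, use $\lfloor m/2\rfloor$ in place of
$m$, and replace $D+Q(z)$ by its average with
$\overline{D+Q(\bar z)}$. The average is real and has degree at most
$m$, and its distance from the real function $\Gamma$ is no larger.
\end{proof}

Without the discretization, the argument says that the optimal errors
are determined, up to a change of degree, by a single convex problem.

\begin{maintheoremalt}
Let $G$ be stable, let $\kappa\ge1$, and let $\hG$ be as in
Theorem~$\ref{th:AAK}$. Let $\gamma_\kappa$ be the infimum of the
numbers $\gamma$ for which there is a stable $F$ such that
\begin{enumerate}
\item[(i)] $\|G-\hG-F\|_\infty\le\gamma$, and
\item[(ii)] $\|H_F\|_1\le4\kappa\gamma$.
\end{enumerate}
Then $\gamma_\kappa\le E_\kappa(G)$, and for every $m\ge0$,
\[
 E_{\kappa+m}(G)\le\Big(1+\frac{4C\kappa}{m+1}\Big)\gamma_\kappa.
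\]
\end{maintheoremalt}

\begin{proof}
If $R$ is stable of degree at most $\kappa$ with error $\gamma$, then
$F=R-\hG$ satisfies (i). Its Hankel operator has rank at most
$2\kappa$ and, by \eqref{eq:lower}, norm at most $2\gamma$. This gives
(ii) and the first inequality. For the second, apply part (2) of the
Main Theorem to any $F$ satisfying (i) and (ii).
\end{proof}

\end{document}
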